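\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newcommand{\R}{\mathbb R}
\newcommand{\BB}{\mathbb B}
\newcommand{\fg}{\mathfrak g}
\newcommand{\fn}{\mathfrak n}
\newcommand{\Lie}{\mathcal L}
\newcommand{\hg}{\widehat g}
\newcommand{\hw}{\widehat w}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\diam}{diam}
\DeclareMathOperator{\inj}{inj}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\vol}{vol}
\newtheorem{definition}{Definition}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\numberwithin{equation}{section}

\begin{document}
\title[Collapsing and the Long-Time Ricci Flow]{Collapsing and the Long-Time Ricci Flow: The Case of Bounded Normalized Diameter}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We consider a Ricci flow on a closed manifold of any dimension, with curvature $O(t^{-1})$ and diameter $O(t^{1/2})$. We prove that every blowdown limit is an expanding soliton. We also prove that the eigenvalues of $t\Ric$ converge uniformly to rational constants, that any collapse occurs at a power rate, and that the limit spaces are orbifolds of a single dimension.
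\end{abstract}
\maketitle

\section{Introduction}

Let $M$ be a closed connected manifold of dimension $n\ge 2$. Let $g(t)$, $t\in[1,\infty)$, be a Ricci flow on $M$ with
\begin{equation}\label{hyp}
\|\Rm(g(t))\|_\infty\le K\,t^{-1},\qquad \diam(M,g(t))\le D\,t^{1/2}.
\end{equation}
If the normalized metrics $\hg(t)=t^{-1}g(t)$ do not collapse then they subconverge to negative Einstein metrics \cite{Ham}, \cite[Theorem 1.3]{FIN}. When $n=3$, Lott proved without a noncollapsing assumption that the flow on the universal cover approaches a homogeneous expanding soliton \cite[Theorem 1.2]{Lott10}. He discussed the case $n>3$ there and left it open. The present paper shows that in every dimension, and along every sequence of times, the limit is an expanding soliton.

Our handling of the collapse resembles the method by which Lott treated the differential form Laplacian under a collapse to a singular space \cite{Lott02}, which rests on work of Fukaya \cite{Fuk} and Cheeger--Fukaya--Gromov \cite{CFG}. One passes to the frame bundle, where the collapse is a nonsingular bundle of nilmanifolds. One records the fibers by flat data of finite rank, together with an inner product. These data are precompact modulo gauge transformations, although their algebraic type may degenerate. Uniform estimates then follow by contradiction from an analysis of the limit. In \cite{Lott02} the flat data form a superconnection and the estimates concern eigenvalues. Here they form a sheaf of nilpotent Lie algebras, and the main estimate says that the Ricci flow shrinks the normalized fibers by a definite factor in bounded logarithmic time.

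Since the universal cover may itself collapse, we take limits in charts. Fix $\rho=\rho(n,K)>0$ so that the exponential maps of the metrics $\hg(s)$ are local diffeomorphisms on balls of radius $2\rho$. Let $\BB\subset\R^n$ be the open ball of radius $\rho$.

\begin{definition}\label{defblow}
Put $g_s(t)=s^{-1}g(st)$. A chart at time $s$ is a map $E:\BB\to M$ given by the exponential map of $\hg(s)$ in an orthonormal frame. A blowdown limit is a smooth limit, on compact subsets of $\BB\times(0,\infty)$, of flows $E_i^*g_{s_i}(\cdot)$, where $s_i\to\infty$ and $E_i$ is a chart at time $s_i$.
\end{definition}

Every such sequence has a convergent subsequence. The blowdown limits are the local pieces of the limiting Ricci flows on \'etale groupoids constructed in \cite{Lott07}. All three theorems below assume (\ref{hyp}).

\begin{theorem}\label{th1}
Every blowdown limit $g_\infty(\cdot)$ is an expanding soliton. That is, near each point of $\BB$ there is a vector field $V$ such that for all $t>0$,
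\[
\Ric(g_\infty(t))+\frac1{2t}\,\Lie_Vg_\infty(t)+\frac1{2t}\,g_\infty(t)=0.
\]
\end{theorem}

The earlier collapsed results that we know for $n>3$ assume an exact symmetry. B\"ohm and Lafuente treated homogeneous flows \cite{BL18}. Lott treated invariant flows on twisted abelian principal bundles \cite{Lott10}. Gindi and Streets treated four-dimensional flows with nilpotent symmetry \cite{GS}, and Gindi treated nilpotent principal bundles with zero bundle curvature \cite{Gin}. Lafuente and Thompson studied the structure of expanding solitons on twisted nilpotent bundles, and mention forthcoming work on the asymptotics of collapsing flows \cite{LT}. Theorem \ref{th1} assumes no symmetry and nothing about the limit space.

The limits have common invariants, which we describe using the following notion.

\begin{definition}\label{defwt}
Let $\fg$ be a real nilpotent Lie algebra of dimension $k$. A weighted basis is a basis $e_1,\dots,e_k$ with real numbers $b_1\ge\dots\ge b_k$ such that $[e_i,e_j]\in\operatorname{span}\{e_l:b_l\ge b_i+b_j\}$. It is optimal if it minimizes $\sum(b_i-1)^2$ among all weighted bases. The $b_i$'s are then called the weights of $\fg$.
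\end{definition}

The weights are well-defined positive rational numbers (Lemma \ref{alg}). They all equal $1$ if $\fg$ is abelian.

\begin{theorem}\label{th2}
There is a nilpotent Lie algebra $\fn$, of dimension $k\in[0,n]$ and with weights $b_1\ge\dots\ge b_k$, such that as $t\to\infty$,\\
1. The eigenvalues of $-2t\Ric(g(t))$ with respect to $g(t)$ converge, uniformly on $M$, to $1-b_1,\dots,1-b_k$ and $n-k$ copies of $1$.\\
2. $\vol(M,g(t))=t^{\frac12(n-\sum b_i)+o(1)}$.
\end{theorem}

The last result describes the collapse.

\begin{theorem}\label{th3}
Let $\fn$ be as in Theorem \ref{th2}.\\
1. Suppose that $k>0$ and let $\epsilon>0$. For all large $t$, there is a Seifert fibration of $M$ over a closed $(n-k)$-dimensional orbifold whose fibers are infranilmanifolds modeled on $\fn$, of $g(t)$-diameter at most $t^{\frac12(1-b_k)+\epsilon}$.\\
2. If $s_i\to\infty$ then any Gromov--Hausdorff limit of $(M,\hg(s_i))$ is a Riemannian orbifold of dimension $n-k$.
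\end{theorem}

Thus a flow which collapses along one sequence of times collapses along all sequences, by the same number of dimensions. We do not prove that the limit metric itself is independent of the sequence, as it is on the universal cover when $n=3$.

Section \ref{s2} introduces a weighted entropy density for flows with exact nilpotent symmetry and proves a rigidity statement for it. Section \ref{s3} estimates how far $g(t)$ is from having such a symmetry, and compares the symmetries at different times. Section \ref{s4} proves the contraction of the fibers and deduces Theorems \ref{th1}--\ref{th3}.

The letters $C$ and $c$ denote positive constants which may depend on the flow, but not on the time. The half-ball is the closed ball of radius $\rho/2$ in $\BB$. We identify inner products with their quadratic forms. When $k=0$, sums over a basis are zero and statements about nonzero vector fields are vacuous.

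\section{Weighted Entropy}\label{s2}

This section concerns Ricci flows that are invariant under a nilpotent Lie algebra of vector fields, whose orbits need not have constant dimension. We define a weighted volume of the orbits and add it to the expander entropy density of \cite{FIN}. The sum is a subsolution of a backward heat equation. It equals $-\infty$ on the singular orbits, so these do not interfere with the maximum principle.

The first lemma is a form of known results in geometric invariant theory. The optimal filtration is that of Kempf \cite{Kem}, used for nilpotent Lie algebras by Lauret \cite{Lau}. The function $\Theta$ is, up to normalization, the logarithm of the $\beta$-volume of B\"ohm and Lafuente \cite{BL18,BL23}. The positivity argument goes back to Heber \cite{Heb}. We include a proof.

\begin{lemma}\label{alg}
1. Optimal bases exist, and they all define the same filtration $\fg^{\ge r}=\operatorname{span}\{e_i:b_i\ge r\}$. The weights are positive and rational, and $\sum b_i^2=\sum b_i$.\\
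2. Fix an optimal basis. Given an inner product $G$, let $\ell_i$ be the distance from $e_i$ to the span of $e_1,\dots,e_{i-1}$ and put $\Theta(G)=\sum(b_i-1)\log\ell_i$. Then $\Theta$ is invariant under $\operatorname{Aut}(\fg)$. It is bounded above on any set of inner products on which the norm of the Lie bracket is bounded.
\end{lemma}
\begin{proof}
Disregard the ordering for the moment. For a given basis, the allowed vectors $b\in\R^k$ form the rational polyhedral cone given by $b_l\ge b_i+b_j$ for each nonzero structure constant $c_{ij}^l$. Only finitely many cones occur, so the minimum is attained, at a rational point. Any two filtrations have a common adapted basis, so strict convexity gives uniqueness. Varying $b$ by scaling gives $\sum b_i^2=\sum b_i$.

Put $\kappa=\sum(b_i-1)^2=\sum(1-b_i)$. If $\kappa=0$ then $\Theta=0$ and we are done, so suppose that $\kappa>0$. Let $\mu$ be the bracket of the associated graded Lie algebra, which is nilpotent. Its structure constants are the $c_{ij}^l$'s with $b_l=b_i+b_j$. Every homogeneous basis of the graded algebra lifts to an optimal basis. Let $\varepsilon_i$ be the standard basis of $\R^k$. For each homogeneous basis, Lagrange multipliers give
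\[
(b_1-1,\dots,b_k-1)=\sum\lambda_{ijl}\,(\varepsilon_l-\varepsilon_i-\varepsilon_j),\qquad\lambda_{ijl}\ge0,
\]
where the sum is over the nonzero structure constants of $\mu$. Adding the components gives $\sum\lambda_{ijl}=\kappa$.

An inner product $G$ on $\fg$ induces a graded one, with the same value of $\Theta$ and with $|\mu|_G$ at most the norm of the bracket of $\fg$. Let $G_0$ be the graded inner product for which the fixed basis is orthonormal. Any graded inner product $G$ is diagonal, with entries $e^{2s_i}$, in some homogeneous $G_0$-orthonormal basis. In that basis,
\[
\Theta(G)=\sum\lambda_{ijl}(s_l-s_i-s_j)\le\kappa\log|\mu|_G-\sum\lambda_{ijl}\log|c_{ij}^l|.
\]
The same multipliers serve for all nearby bases, and the set of these bases is compact. Hence $\Theta(G)\le\kappa\log|\mu|_G+C$. An automorphism preserves the filtration and so changes $\Theta$ by an additive constant. Applying the bound to its positive and negative powers shows that this constant is zero.

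It remains to prove positivity. The function $\kappa\log|\mu|_G-\Theta(G)$ is bounded below on the complete manifold of graded inner products, so its gradient tends to zero along some sequence. Write $\mu$ in orthonormal bases, normalize it and take a limit. We get a nilpotent bracket $\nu$ on Euclidean $\R^k$, graded by $H=\operatorname{diag}(b_i)$, such that
\begin{equation}\label{crit}
\kappa\,\langle A\cdot\nu,\nu\rangle=\tr((H-I)A)
\end{equation}
for all symmetric $A$ commuting with $H$. Here $(A\cdot\nu)(x,y)=A\nu(x,y)-\nu(Ax,y)-\nu(x,Ay)$. Suppose that $b_i\le0$ and put $X=\ad_\nu\varepsilon_i$. Then $X\cdot\nu=0$ and $[H,X]=b_iX$. With $A=[X,X^T]$, equation (\ref{crit}) reads $\kappa|X^T\cdot\nu|^2=b_i|X|^2$. So $X^T$ is a derivation and preserves the lower central series. Then $XX^T$ is nilpotent, whence $X=0$. Now let $A$ be the projection onto $\R\varepsilon_i$. The left side of (\ref{crit}) is nonnegative and the right side is $b_i-1<0$, a contradiction.
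\end{proof}

We fix one optimal basis for each isomorphism class of Lie algebras, so that $\Theta$ becomes an invariant of the pair $(\fg,G)$. If $\fg$ has a Haar measure, with respect to which determinants are taken, put
\begin{equation}\label{Phi}
\Phi(G)=\Theta(G)+\tfrac12\log\det G.
\end{equation}
Write $\beta=\sum b_i$ and $b_{k+1}=0$. In any optimal basis,
\begin{equation}\label{Phi2}
\Phi(G)=\text{const}+\sum_{m=1}^k(b_m-b_{m+1})\log|e_1\wedge\dots\wedge e_m|_G.
\end{equation}
Thus $e^\Phi$ extends continuously to semidefinite forms and vanishes exactly on the degenerate ones. Also $\Phi(\lambda G)=\Phi(G)+\frac\beta2\log\lambda$, and
\begin{equation}\label{Phimon}
G\le J\quad\Longrightarrow\quad\Phi(J)-\Phi(G)\ge\frac{b_k}2\log\frac{\det J}{\det G}\ge0.
\end{equation}

\begin{definition}\label{defmodel}
A local model consists of\\
1. A Ricci flow $g(t)$, $t\in(0,\infty)$, on $\BB$,\\
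2. A solution $f$ of $\partial_tf=-\Delta f+|\nabla f|^2-R$, and\\
3. A Lie algebra $\fg$ of vector fields that preserve each $g(t)$ and each $f(t)$, with a weighted basis $\xi_1,\dots,\xi_k$ such that $b_k>0$ and $\sum b_i^2=\sum b_i=\beta$.\\
The basis need not be optimal. For a choice of the constant, we put
\begin{align}
\phi&=\mathrm{const}+\sum_m(b_m-b_{m+1})\log|\xi_1\wedge\dots\wedge\xi_m|_{g(t)},\notag\\
w&=t\left(2\Delta f-|\nabla f|^2+R\right)-f+\phi+\frac{n-\beta}2\log t.\label{w}
\end{align}
\end{definition}

The function $w$ is unchanged if the same constant is added to $f$ and $\phi$. If $g(t)$ and $f(t)$ are rescaled to $s^{-1}g(st)$ and $f_s(t)=f(st)-\frac n2\log s$, then $w(t)$ becomes $w(st)$.

Call a point regular if the $\xi_i$'s are linearly independent there. At a given regular point and time, a constant triangular change of basis makes the vectors $e_i=\xi_i$ orthonormal. The new basis is still weighted, and $\phi$ changes by a constant. Complete the $e_i$'s to an orthonormal basis $e_1,\dots,e_n$ of the tangent space and put
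\[
B=\sum_{i\le k}b_i\,e_i\otimes e_i,\qquad A_{ipq}=\langle\nabla_{e_p}\xi_i,e_q\rangle,\qquad c_{ijp}=\langle[\xi_i,\xi_j],e_p\rangle.
\]
We use the metric to view $B$ as a symmetric $2$-tensor or as an endomorphism. Put $S=\Ric+\nabla^2f$ and $L=\partial_t+\Delta-2\nabla f\cdot\nabla$.

\begin{proposition}\label{ident}
On the regular set,
\begin{gather}
\partial_t\phi-\langle\nabla f,\nabla\phi\rangle=-\langle S,B\rangle,\qquad(\partial_t-\Delta)\phi=-Q,\label{phieq}\\
Lw=2t\left|S+\frac{g-B}{2t}\right|^2+Q,\label{weq}
\end{gather}
where $Q$ is the nonnegative function
\begin{equation}\label{Q}
Q=\frac14\sum_{i,j,l\le k}(b_l-b_i-b_j)c_{ijl}^2+2\sum_{i<j\le k<p}(b_i-b_j)A_{ipj}^2+\sum_{i\le k<p,q}b_iA_{ipq}^2.
\end{equation}
\end{proposition}
\begin{proof}
We use the invariance of $g$ and $f$ only through the identities
\begin{equation}\label{kill}
A_{ipq}=-A_{iqp},\qquad\Delta\xi_i=-\Ric(\xi_i),\qquad\xi_i\xi_if=0.
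\end{equation}
Put $\psi_m=\log|\xi_1\wedge\dots\wedge\xi_m|$. Then $\partial_t\psi_m=-\sum_{i\le m}\Ric(e_i,e_i)$ and
\[
\langle\nabla f,\nabla\psi_m\rangle=-\sum_{i\le m}\langle\nabla_{\xi_i}\xi_i,\nabla f\rangle=\sum_{i\le m}\nabla^2f(e_i,e_i).
\]
This gives the first equation in (\ref{phieq}).

Next, $(\partial_t-\Delta)\langle\xi_i,\xi_j\rangle=-2\langle\nabla\xi_i,\nabla\xi_j\rangle$. Differentiating the logarithm of the Gram determinant gives
\begin{equation}\label{psi}
(\partial_t-\Delta)\psi_m=-\sum_{i\le m}\sum_{p,q}A_{ipq}^2+\frac12\sum_{i,j\le m}\sum_p(A_{ipj}+A_{jpi})^2.
\end{equation}
We have $c_{ijp}=A_{ipj}-A_{jpi}$. As the weights are positive, this vanishes unless $p<\min(i,j)$. Hence the terms with $p>m$ in the second sum cancel the terms in the first sum with exactly one of $p,q$ greater than $m$. For $i,j,l\le k$,
\[
2A_{ijl}=c_{jil}+c_{jli}+c_{ilj},
\]
and at most one term on the right is nonzero. Summing over $i,j,l\le m$, we get $\sum A_{ijl}^2=\frac34\sum c_{ijl}^2$ and so $\sum(A_{ilj}+A_{jli})^2=2\sum c_{ijl}^2$. If $i\le m<j,l\le k$ then $2A_{ijl}=c_{jli}$. Therefore (\ref{psi}) equals
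\[
\frac14\sum_{i,j,l\le m}c_{ijl}^2-\frac14\sum_{l\le m<i,j\le k}c_{ijl}^2-2\sum_{i\le m<j\le k<p}A_{ipj}^2-\sum_{i\le m}\sum_{p,q>k}A_{ipq}^2.
\]
The first two terms add up to $\frac14\sum(1_{i\le m}+1_{j\le m}-1_{l\le m})c_{ijl}^2$. Multiplying by $b_m-b_{m+1}$ and summing over $m$ gives the second equation in (\ref{phieq}).

From (\ref{phieq}), $L\phi=-2\langle S,B\rangle+Q$. Perelman's computation \cite[Section 9]{Per} gives $L(2\Delta f-|\nabla f|^2+R)=2|S|^2$. Also $Lf=-|\nabla f|^2-R$. Hence
\[
Lw=2t|S|^2+2\tr S-2\langle S,B\rangle+\frac{n-\beta}{2t}+Q.
\]
As $|g-B|^2=n-2\sum b_i+\sum b_i^2=n-\beta$, this is (\ref{weq}).
\end{proof}

For abelian $\fg$ with all $b_i=1$, equation (\ref{weq}) is a pointwise form of Lott's monotonicity formula \cite{Lott10}. The next definition expresses that the space of orbits is compact and connected.

\begin{definition}\label{defclosed}
Consider finitely many local models with the same weights, on disjoint copies of $\BB$. Call two points similar if $f$, $\phi$ and $w$ have the same values at them for all $t$. The family is a closed model if\\
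1. Every point is similar to a point in one of the half-balls, and\\
2. The graph on the half-balls, with an edge between two of them when they contain similar points, is connected.
\end{definition}

\begin{proposition}\label{rigid}
In a closed model, $m(t)=\max w(\cdot,t)$ is finite and nondecreasing. If $m$ is constant then $w$ is constant, all points are regular,
\begin{equation}\label{sol}
-2t\Ric=g-B,
\end{equation}
and $g(\cdot)$ is an expanding soliton in the sense of Theorem \ref{th1}.
\end{proposition}
\begin{proof}
We first show that regular points exist. Let $y$ be a point where $\fg(y)\subset T_y\BB$ has maximal dimension, and suppose that $\xi\in\fg$ vanishes at $y$. The flow of $\xi$ preserves the inner product $|\eta(y)|^2+|\nabla\eta(y)|^2$ on $\fg$. So $\ad\xi$ is both skew and nilpotent, hence zero, and $\nabla\xi$ annihilates $\fg(y)$. By constancy of rank, $\xi$ belongs to a smooth family $\xi_z\in\fg$ with $\xi_z(z)=0$. Differentiating in $z$ shows that $\nabla\xi(y)$ takes values in $\fg(y)$. Being skew, it vanishes, so $\xi=0$.

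As $e^w$ is continuous, $m(t)$ is attained, finite and continuous. At a maximum point, (\ref{weq}) gives $\partial_tw\ge0$. Hence $m$ is nondecreasing.

Suppose that $m$ is constant. By the strong maximum principle, applied in reversed time, the set where $w(\cdot,t)=m$ is open. It is also closed, so by Definition \ref{defclosed}.2 it is everything. Thus all points are regular, $Q=0$ and $S=-(g-B)/2t$. Since $\langle g-B,B\rangle=0$, equation (\ref{phieq}) gives $\Delta\phi=\langle\nabla f,\nabla\phi\rangle$. The maximum principle now shows that $\phi$ is constant in space. So is $\tr S=R+\Delta f$ and hence, by (\ref{w}), so is $t(\Delta f-|\nabla f|^2)-f$. Comparing its values at a maximum and at a minimum of $f$ gives $\max f\le\min f$. This proves (\ref{sol}).

At each point, the endomorphism $B$ is determined by the metric and a fixed flag. So $\partial_tg=(g-B)/t$ is an ordinary differential equation. Its solution scales the eigenspaces of $B$ at time one by powers of $t$. Hence the endomorphism $B$ is independent of $t$.

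Let $H_y\in\operatorname{End}(\fg)$ correspond to $B$ under evaluation at $y$. The vanishing of the first sum in (\ref{Q}) says that $H_y$ is a derivation. The vanishing of the third says that the distribution orthogonal to the orbits is integrable. The vanishing of the second says that $e_p\langle\xi_i,\xi_j\rangle=2A_{ipj}=0$ when $p>k$ and $b_i\ne b_j$. So $H_y$ has a constant value $H$ on a local leaf $\Sigma$ of that distribution.

Near a point of $\Sigma$, define a local flow by $\eta_u(\exp(\xi)z)=\exp(e^{uH}\xi)z$ for $z\in\Sigma$ and small $\xi\in\fg$. It normalizes $\fg$, and its differential along $\Sigma$ is $e^{uB}$. The tensors $\eta_u^*g(t)$ and $g(t)(e^{2uB}\cdot,\cdot)$ are $\fg$-invariant and agree along $\Sigma$, so they are equal. If $V$ is $-\frac12$ times the generator of $\eta_u$ then $\Lie_Vg=-B$. With (\ref{sol}), this is the soliton equation.
\end{proof}

\section{Nilpotent Structures}\label{s3}

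We return to the flow (\ref{hyp}), which has only approximate symmetries. Working on the frame bundle, we bound the failure of symmetry by the diameter of the collapsed fibers. We then identify the structures at two comparable times, with an error that is again controlled by that diameter. Both estimates come from the lattice in the fiber, which acts by exact symmetries.

By Shi's estimates \cite{Shi}, each covariant derivative of $\Rm(\hg(s))$ is bounded for $s\ge2$. Hence in a chart at time $s$, the flow $g_s(t)$ has uniform $C^\infty$-bounds for $t$ in a compact subset of $(0,\infty)$ and $s$ large. By volume comparison there is a number $\mathcal N$ such that at each time, $M$ is covered by the images of the half-balls of $\mathcal N$ charts. One of these charts can be prescribed.

\begin{lemma}\label{heat}
There is a solution of $\partial_tf=-\Delta f+|\nabla f|^2-R$ on $M\times[4,\infty)$ with $|f-\log\vol(M,g(t))|\le C$ and $|\nabla^lf|\le C_l\,t^{-l/2}$ for all $l\ge1$.
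\end{lemma}
\begin{proof}
As in \cite{FIN}, solve $\partial_tu=-\Delta u+Ru$ backward from a time $T$, with positive data of mass one. The mass is conserved. The parabolic Harnack inequality, applied along a chain of at most $\mathcal N$ charts, gives $\max u(2t)\le C\min u(t)$ for $2\le t\le T/4$. The volumes at times $t$ and $2t$ are comparable. Hence $u\cdot\vol(M,g(t))$ is bounded above and below for $4\le t\le T/4$. Apply the Schauder estimates in charts, let $T\to\infty$ along a subsequence and put $f=-\log u$.
\end{proof}

We fix such an $f$. For a metric $h$ on $M$, let $F(h)$ be its orthonormal frame bundle with the canonical metric, and put $d=\dim F(h)$. A local Killing field of $h$ lifts to an $O(n)$-invariant Killing field on $F(h)$.

\begin{definition}\label{defstr}
A structure at time $s$ is a pair $\sigma=(h,\fn)$, where $h$ is a metric with $\|h-\hg(s)\|_{C^{10}(\hg(s))}\le\frac1{10}$ and $\fn$ is a locally constant sheaf of nilpotent Lie algebras of Killing fields of $h$, such that\\
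1. The orbits of the lifted fields are the fibers of a fiber bundle $F(h)\to Y$, and\\
2. If $W$ is the preimage of a contractible open subset of $Y$ then the lifted fields generate a free action of a simply-connected group $N$ on the universal cover $\widetilde W$, and the covering group is a lattice $\Gamma\subset N$.\\
The rank of $\sigma$ is $\dim N$. Its size $\delta(\sigma)$ is the maximal intrinsic diameter of a fiber.
\end{definition}

We use the structure theory of collapsed metrics with bounded diameter and bounded derivatives of curvature in the following form. See \cite{Fuk} and \cite[Theorems 1.3 and 2.6, Propositions 3.6 and 4.9, Section 7]{CFG}. This is also the geometric input of \cite[Section 3]{Lott02}.

\begin{proposition}[Fukaya, Cheeger--Fukaya--Gromov]\label{cfg}
Let $s_i\to\infty$. After passing to a subsequence, the spaces $F(\hg(s_i))$ converge in the $O(n)$-equivariant Gromov--Hausdorff topology to a smooth closed Riemannian manifold $Y_\infty$. There are structures $(h_i,\fn_i)$ at the times $s_i$, of rank $d-\dim Y_\infty$, whose sizes tend to zero and for which $\|h_i-\hg(s_i)\|_{C^{10}}\to0$.
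\end{proposition}

From now on, $k$ is the largest rank of a sequence of structures whose times tend to infinity and whose sizes tend to zero.

For a germ $a$ of a vector field at $x$, put
\begin{equation}\label{GJ}
G_{x,t}(a)=t^{-1}|a(x)|^2_{g(t)},\qquad J_{x,t}(a)=G_{x,t}(a)+|\nabla a(x)|^2_{g(t)}.
\end{equation}
These are unchanged when the flow is rescaled, and we use the same notation in models. Let $\sigma$ be a structure at time $s$. For $a\in\fn_x$, let $\|a\|_x$ be the length of its lift at any frame over $x$. Then $\|a\|_x^2$ is uniformly comparable to $J_{x,s}(a)$. So $J$ measures the orbits in the frame bundle and is positive-definite on $\fn_x$, while $G$ measures the orbits in $M$ and may be degenerate.

A Killing field satisfies $\nabla^2a=\Rm*\,a$. Hence its derivatives up to order five at $x$ are bounded by $C\|a\|_x$, its norm changes by a bounded factor along a path of bounded length, and $\|[a,a']\|_x\le C\|a\|_x\|a'\|_x$. The fiber through a frame over $x$ is $\Gamma\backslash N$, with the left-invariant metric given by $\|\cdot\|_x$. In particular, any two fibers are $C$-biLipschitz. We give $\fn_x$ the Haar measure for which $\Gamma$ has covolume one, and put
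\begin{equation}\label{zeta}
\zeta_\sigma(x,t)=\tfrac12\log\det\left(J_{x,t}|_{\fn_x}\right)-f(x,t)+\tfrac n2\log t.
\end{equation}
We give $Y$ the quotient metric.

\begin{lemma}\label{basic}
There are $s_0,\delta_0,r,C>0$ such that any structure of rank $k$, time $s\ge s_0$ and size $\delta\le\delta_0$ has the following properties.\\
1. The curvature of $Y$ is bounded by $C$, $C^{-1}\le\vol(Y)\le C$ and $\inj(Y)>r$.\\
2. Let $p$ be a frame over $x$, let $W$ be the preimage of the $r$-ball around its image in $Y$ and let $\widetilde p\in\widetilde W$ be a lift. The map $\Xi(y,a)=\exp(a)\cdot\exp_{\widetilde p}(y)$, defined for horizontal $y$ with $|y|<r$ and for $a\in\fn_x$, is a diffeomorphism onto $\widetilde W$. Where $\|a\|_x<r$, it distorts lengths by at most a factor of two and its second derivatives are bounded by $C$.\\
3. There is a basis $a_1,\dots,a_k\in\log\Gamma$ of $\fn_x$ with $\|a_j\|_x\le C\delta$, in which any $a\in\fn_x$ has coefficients bounded by $C\delta^{-1}\|a\|_x$.\\
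4. $|\zeta_\sigma(\cdot,s)|\le C$.\\
5. If $\tau$ is a function or a $2$-tensor on $M$ then with respect to $\hg(s)$,
\[
|\Lie_a\tau|(x)+|\nabla\Lie_a\tau|(x)\le C\,\delta\,\|\tau\|_{C^3}\,\|a\|_x\qquad(a\in\fn_x).
\]
\end{lemma}
\begin{proof}
1. The bounds on Killing fields control the second fundamental forms of the fibers and the O'Neill tensor. So $Y$ has bounded curvature, and its components are isometric and of bounded diameter. Suppose that $\vol(Y_i)\to0$ for a sequence with $s_i\to\infty$ and $\delta_i\to0$. Then any limit of $F(h_i)$ has dimension less than $d-k$. The same holds for $F(\hg(s_i))$, which is uniformly biLipschitz to $F(h_i)$. By Proposition \ref{cfg}, this contradicts the maximality of $k$. The injectivity radius bound now follows from Cheeger's lemma.

2. The points $\exp_{\widetilde p}(y)$ form a section of $\widetilde W$ over the ball, and $\exp:\fn_x\to N$ is a diffeomorphism. So $\Xi$ is a diffeomorphism. Its differential at the origin is an isometry. After decreasing $r$, the estimates follow from the bounds on the curvature and on the Killing fields.

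3. The set $\Gamma\widetilde p$ is $\delta$-dense in $N\widetilde p$. Given an orthonormal basis $\{e_j\}$ of $\fn_x$, part 2 therefore provides $a_j\in\log\Gamma$ with $\|a_j-10k\delta e_j\|_x\le2\delta$.

4. All fibers have volume comparable to $(\det J_{x,s})^{1/2}$. By part 1, so does $F(h)$ and hence so does $(M,\hg(s))$. Now use Lemma \ref{heat}.

5. Pull back by a chart $E$ centered at $x$, and let $\eta_u$ be the flow of $a_j$. Since $\exp(a_j)$ is a covering transformation of $\widetilde W$, we have $E\circ\eta_1=E$ near the origin. Thus
\[
0=\eta_1^*\tau-\tau=\Lie_{a_j}\tau+\int_0^1(1-u)\,\eta_u^*\Lie_{a_j}^2\tau\,du.
\]
The $1$-jet of the integral is bounded by $C\delta^2\|\tau\|_{C^3}$. Part 3 gives the claim for a general $a$.
\end{proof}

Call a structure fine if it satisfies the hypotheses of Lemma \ref{basic}.

\begin{proposition}\label{cont}
There is a constant $C_0$, and for each $T\ge1$ there are $s_T,\delta_T,C_T>0$, with the following property. Let $\sigma=(h,\fn)$ be a fine structure of time $s\ge s_T$ and size $\delta\le\delta_T$, and let $s'\in[s,Ts]$. Then there are a fine structure $\sigma'=(h',\fn')$ at time $s'$ and an isomorphism $\iota:\fn\to\fn'$ of sheaves of Lie algebras, taking $\log\Gamma$ onto $\log\Gamma'$, such that
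\begin{equation}\label{iota}
J_{x,s'}(\iota a-a)\le C_T\,\delta\,J_{x,s'}(a)\qquad(x\in M,\ a\in\fn_x).
\end{equation}
If $J_{x,s'}\le\Lambda^2J_{x,s}$ on $\fn_x$ for one point $x$, then $\delta(\sigma')\le C_0\Lambda\delta$.
\end{proposition}
\begin{proof}
The spaces $F(\hg(s'))$ and $F(h)$ are $C_T$-biLipschitz. By Lemma \ref{basic}.1, their limits as $s\to\infty$ and $\delta\to0$ have dimension $d-k$. Arguing by contradiction from Proposition \ref{cfg}, we can choose $s_T$ and $\delta_T$ so that there is a fine structure $\sigma'$ at time $s'$ whose size is below any prescribed positive bound depending on $T$.

Let $\Pi:F(h)\to F(h')$ be the $O(n)$-equivariant diffeomorphism induced by $((h')^{-1}h)^{1/2}$. It covers the identity of $M$. The first two derivatives of $\Pi$ and $\Pi^{-1}$ are bounded by $C_T$. Fix a frame $p$ over $x$, and let $W'$ and $\Xi'$ be given by Lemma \ref{basic}.2 for $\sigma'$ at $\Pi(p)$. As both sizes are small, there are preimages $W_1$, $W_2'$, $W_3$ of smaller balls, centered at the images of $p$ in $Y$ or of $\Pi(p)$ in $Y'$, with
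\[
\Pi(W_3)\subset W_2'\subset\Pi(W_1)\subset W'.
\]
The inclusions $W_3\subset W_1$ and $W_2'\subset W'$ are homotopy equivalences. Hence $\Pi$ induces an isomorphism $\Gamma\to\Gamma'$. By Mal'cev rigidity this extends uniquely to an isomorphism $N\to N'$, which gives an isomorphism of the lifted sheaves over $W_1$. By uniqueness, these local isomorphisms agree on overlaps and commute with $O(n)$. They therefore define $\iota$ on $M$.

Let $a_j$ be as in Lemma \ref{basic}.3. The image under $\Pi$ of the closed flow line of $a_j$ through $p$ lifts to a curve $[0,1]\to\widetilde W'$ from $\Xi'(0,0)$ to $\Xi'(0,\iota a_j)$. Its speed is at most $C_T\delta$ and its acceleration is at most $C_T\delta^2$. It stays in the region where $\Xi'$ is controlled. By Taylor's formula in these coordinates, its initial velocity is within $C_T\delta^2$ of the lift of $\iota a_j$ at $\Pi(p)$. Projecting to $M$ and using Lemma \ref{basic}.3, we obtain for all $x$ and $a$ that
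\[
\|\iota a\|_x\le C_T\|a\|_x,\qquad|(\iota a-a)(x)|_h\le C_T\,\delta\,\|a\|_x.
\]
The first inequality bounds the second derivatives of $\iota a-a$ in a chart. Interpolating with the second gives $|\nabla(\iota a-a)(x)|\le C_T\delta^{1/2}\|a\|_x$, and (\ref{iota}) follows.

We may assume that $C_T\delta_T\le\frac14$. Under the last hypothesis, $\|\iota a\|_x\le C\Lambda\|a\|_x$ with $C$ independent of $T$. So $\iota$ induces a $C\Lambda$-Lipschitz diffeomorphism from one fiber of $\sigma$ to one fiber of $\sigma'$. As the fibers of $\sigma'$ are mutually $C$-biLipschitz, the bound on $\delta(\sigma')$ follows.
\end{proof}

\section{Blowdown Limits}\label{s4}

The entropy is used twice in this section. We first apply it to a limit flow, with the weights of the limit Lie algebra, and conclude that the fibers contract. This makes the errors of Section \ref{s3} summable over all time. We then apply it on $M$ itself, with the weights of the actual fiber, and obtain a quantity that converges as $t\to\infty$. This convergence gives a conclusion along every sequence of times.

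Given a Lie algebra of vector fields with a Haar measure, we use an optimal basis and choose the constant in Definition \ref{defmodel} so that $\phi=\Phi(tG_{x,t})$. Put
\[
\hw=\Phi(J)-f+\tfrac n2\log t=\Theta(J)+\zeta.
\]
Then (\ref{w}) becomes
\begin{equation}\label{split}
w=t\left(2\Delta f-|\nabla f|^2+R\right)+\hw-\big(\Phi(J)-\Phi(G)\big).
\end{equation}
The first term is bounded by Lemma \ref{heat}, so $w\le\hw+C$ by (\ref{Phimon}).

\begin{proposition}\label{contract}
Given $\Lambda>0$, there are $s_*,\delta_*,c>0$ and $T_*\ge2$ such that for any fine structure of time $s\ge s_*$ and size at most $\delta_*$, and any $x\in M$, the following hold on $\fn_x$.\\
1. $G_{x,s}\ge c\,J_{x,s}$.\\
2. $J_{x,ts}\le\Lambda^2J_{x,s}$ for some $t\in[2,T_*]$.
\end{proposition}
\begin{proof}
If not, there are fine structures $\sigma_i$ of time $s_i\ge i$ and size at most $1/i$, and points $x_i$, for which the conclusion fails with $c=1/i$ and $T_*=i$.

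\emph{Step 1: The limit flow.} For each $j\ge0$, choose $\mathcal N$ charts at time $4^js_i$ whose half-balls cover $M$. Call them the charts of level $j$. Let $x_i$ be the center of the first chart of level zero. Put $v_i=\log\vol(M,\hg(s_i))$. Pull back $g_{s_i}(t)$, $f_{s_i}(t)-v_i$ and $\fn_i$ by all of these charts. Multiply the Haar measure by $e^{v_i}$, so that $\zeta$ is unchanged. In each chart, choose a basis of $\fn_i$ that is orthonormal for $J$ at the center, at rescaled time one. By Lemmas \ref{heat} and \ref{basic}.4, the density of the Haar measure in this basis is bounded above and below.

Along a diagonal subsequence, the metrics and functions converge smoothly on each copy of $\BB\times(0,\infty)$. The basis fields converge in $C^3$, and the structure constants and Haar measures converge. Each ball thus carries a $k$-dimensional nilpotent Lie algebra $\fg$ of vector fields. By Lemma \ref{basic}.5, these preserve the limits $g(t)$ and $f(t)$ for all $t$. In particular they are smooth.

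Call two points related if they are limits, along some subsequence, of points with the same image in $M$. The local transition maps then subconverge to a germ of a diffeomorphism that preserves $g(t)$, $f(t)$, $\fg$ and the Haar measure. For each $j$, every point is related to a point in a half-ball of level $j$. As $M$ is connected, the half-balls of a given level are connected to each other by chains of related points. So the Lie algebras $\fg$ are all isomorphic. We use their optimal bases to define $\phi$, $w$, $\hw$ and $B$. By Lemma \ref{alg}, the transition germs preserve these too. Hence the balls of each level form a closed model, and $m(t)$ does not depend on the level.

\emph{Step 2: Its long-time behavior.} For fixed $t\ge1$ and large $i$, compare $\sigma_i$ with a fine structure at time $ts_i$ by Proposition \ref{cont}. Lemma \ref{basic}.4 and (\ref{iota}) show that in the limit, $|\zeta(\cdot,t)|\le C$ with $C$ independent of $t\ge1$. The curvature bound controls the norm of the bracket with respect to $J$. So $\Theta(J)$ is bounded above by Lemma \ref{alg}, and hence so are $\hw$ and $w$. (Constants may now depend on the limit flow.) By Proposition \ref{rigid}, $m(t)$ increases to a finite limit $m_\infty$.

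At time $4^j$, the form $J$ varies by a bounded factor over each ball of level $j$. So $\hw(\cdot,4^j)$ has bounded oscillation. Its supremum is at least $m(1)-C$. Thus $\hw(\cdot,4^j)$ is bounded, uniformly in $j$.

Rescale the model of level $j$ by $4^j$. Subtract one constant from $f$ and $\phi$ so that $f$ is bounded at time one. In each ball, apply the Gram--Schmidt process to the optimal basis, using $J$ at the center and at time one. The constant in $\phi$ then equals the value of $\hw+f$ there, so it is bounded. The metrics, functions and Killing fields have bounds independent of $j$. Hence any sequence of these models has a convergent subsequence, along which $e^\phi$ and $e^w$ converge locally uniformly. The condition of being a weighted basis is closed. The conditions of Definition \ref{defclosed} pass to the limit because the half-balls are compact. So the limit is a closed model with $m\equiv m_\infty$.

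We apply Proposition \ref{rigid} to all such limits, on the half-balls and for times in $[1,4]$. It follows that in the flow of Step 1,
\begin{equation}\label{late}
w(\cdot,t)\to m_\infty\quad\text{and}\quad|2t\Ric+g-B|\to0
\end{equation}
uniformly as $t\to\infty$.

\emph{Step 3: Contraction.} By (\ref{split}), (\ref{late}) and the upper bound on $\hw$, the difference $\Phi(J)-\Phi(G)$ is bounded for large $t$. By (\ref{Phimon}), $J\le CG$ for large $t$. So all points are regular, and $G$ is positive-definite at all times. For $\xi\in\fg$ and large $t$, (\ref{late}) gives
\begin{equation}\label{decay}
t\,\partial_tG_{y,t}(\xi)=-t^{-1}(2t\Ric+g)(\xi,\xi)\le-(b_k-o(1))\,G_{y,t}(\xi).
\end{equation}
As $b_k>0$, the forms $G_{y,t}$ and $J_{y,t}$ tend to zero. Let $y$ be the center of the first ball of level zero. Then $G_{y,1}\ge2cJ_{y,1}$ for some $c>0$, and $J_{y,t}\le\frac12\Lambda^2J_{y,1}$ for some $t\ge2$. For large $i$, this contradicts the choice of $\sigma_i$ and $x_i$.
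\end{proof}

\noindent{\bf Proof of Theorem \ref{th1} :}
Apply Proposition \ref{contract} with $\Lambda=1/(2C_0)$, and Proposition \ref{cont} with $T=T_*$. By the definition of $k$, there is a fine structure $\sigma_0$ that is late and small enough for both. Inductively, we obtain fine structures $\sigma_j=(h_j,\fn_j)$ of times $r_j$ and sizes $\delta_j$ with
\begin{equation}\label{chain}
2\le r_{j+1}/r_j\le T_*,\qquad\delta_{j+1}\le\delta_j/2,
\end{equation}
and lattice-preserving isomorphisms $\iota_j:\fn_j\to\fn_{j+1}$ satisfying (\ref{iota}). Let $\fn$ denote the common isomorphism type of the stalks, and $b_1\ge\dots\ge b_k$ its weights. By Proposition \ref{contract}.1, $k\le n$, and $G_{x,t}$ is uniformly comparable to $J_{x,t}$ on $\fn_j$ as long as $t/r_j$ stays in a compact subset of $(0,\infty)$.

Define smooth functions $w_j$ and $\hw_j$ on $M\times[4,\infty)$ by (\ref{split}), using $\fn_j$. They are globally defined because the monodromy of $\fn_j$ preserves the bracket and the Haar measure. By Lemma \ref{alg}, Lemma \ref{basic}.4 and the bound on the bracket, they are bounded above on $[r_j,r_{j+1}]$, uniformly in $j$.

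Rescale by $r_j$ and repeat the proof of Proposition \ref{ident} at a time in $[1,T_*]$. A basis that is orthonormal at the given point has bounded $1$-jets there, as $G$ and $J$ are comparable. The bracket relations are exact. Apply Lemma \ref{basic}.5 to the metric and to $f$ minus a constant. Since $\Delta\xi+\Ric(\xi)=\operatorname{div}\Lie_\xi g-\frac12\nabla\tr\Lie_\xi g$, it shows that the three identities (\ref{kill}) hold with errors $O(\delta_j)$. Hence so does (\ref{weq}). In the original scale,
\begin{equation}\label{almost}
t\,Lw_j\ge-C\delta_j\qquad\text{on }M\times[r_j,r_{j+1}].
\end{equation}
Next, $\iota_j$ preserves the bracket and the Haar measure. By (\ref{iota}) it changes $G$ by a factor $1+O(\delta_j^{1/2})$. So for each $T>1$ and large $j$,
\begin{equation}\label{jump}
|w_{j+1}-w_j|\le C_T\,\delta_j^{1/2}\qquad\text{on }M\times[T^{-1}r_j,Tr_j].
\end{equation}

Put $m(t)=\max_Mw_j(\cdot,t)$ for $t\in[r_j,r_{j+1})$. By (\ref{almost}) at a maximum point, and by (\ref{jump}),
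\[
m(t')\ge m(t)-C\sum_{l\ge j}\delta_l^{1/2}\qquad\text{for }t'\ge t\ge r_j\text{ and }j\text{ large}.
\]
The sum tends to zero by (\ref{chain}), and $m$ is bounded above. Hence $m(t)$ has a finite limit $m_\infty$ as $t\to\infty$.

Now consider any blowdown limit, given by $s_i$ and $E_i$. Choose $j=j(i)$ with $s_i\in[r_j,r_{j+1})$. For fixed $t>0$, the time $ts_i$ lies a bounded number of intervals away from $r_j$. So (\ref{jump}) gives
\[
\max_Mw_{j(i)}(\cdot,ts_i)\to m_\infty.
\]
The function $\hw_{j(i)}(\cdot,s_i)$ is bounded above, has bounded oscillation and has maximum at least $m(s_i)-C$. Hence it is bounded.

Include $E_i$ in a family of $\mathcal N$ charts at time $s_i$ whose half-balls cover $M$. Pull back $g_{s_i}$, $f_{s_i}$ and $\fn_{j(i)}$. Normalize the constants and the optimal bases as in Step 2 above, and pass to a subsequential limit. By Lemma \ref{basic}.5, the limit fields preserve $g(t)$ and $f(t)$. We obtain a closed model with weights $b_1,\dots,b_k$ and $m\equiv m_\infty$, one of whose balls is the given blowdown limit. Proposition \ref{rigid} proves the theorem. $\square$

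\medskip
\noindent{\bf Proof of Theorem \ref{th2} :}
Let $B_j$ be the tensor $B$ on $M$ defined by $\fn_j$. The preceding proof shows that (\ref{sol}) holds in every limit, with $B$ the limit of the $B_j$'s. Since any sequence of charts has a convergent subsequence,
\begin{equation}\label{unif}
\lim_{j\to\infty}\ \max_{M\times[r_j,r_{j+1}]}|2t\Ric+g-B_j|=0.
\end{equation}
The eigenvalues of $B_j$ are $b_1,\dots,b_k$ and $n-k$ zeros, which proves part 1. In particular $tR\to-\frac12(n-\beta)$ uniformly. Part 2 follows by integrating $\frac d{dt}\vol(M)=-\int_MR\,d\!\vol$. $\square$

\medskip
\noindent{\bf Proof of Theorem \ref{th3} :}\\
{\bf 1.} By Proposition \ref{contract}.1, the lifts of the fields in $\fn_j$ make a definite angle with the $O(n)$-orbits in $F(h_j)$. So $O(n)$ acts on the base $Y_j$ with finite isotropy groups, and $Y_j/O(n)$ is an orbifold of dimension $n-k$. The induced map $M\to Y_j/O(n)$ is a Seifert fibration. Its fibers are the quotients of $\Gamma\backslash N$ by these isotropy groups, which act freely and affinely.

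Fix $x$ and $a\in(\fn_0)_x$, and put $a^{(j)}=\iota_{j-1}\cdots\iota_0a$. By (\ref{unif}), the inequality (\ref{decay}) holds for $a^{(j)}$ on $[r_j,r_{j+1}]$. Passing from $a^{(j)}$ to $a^{(j+1)}$ changes $G$ by a factor $1+O(\delta_j^{1/2})$. With Proposition \ref{contract}.1, this gives
\[
J_{x,r_j}(a^{(j)})\le C_\epsilon\,r_j^{-b_k+\epsilon}\,J_{x,r_0}(a).
\]
As the $\iota_j$'s preserve the lattices, $\delta_j\le C_\epsilon\, r_j^{(-b_k+\epsilon)/2}$. For $t\in[r_j,r_{j+1}]$, the fibers of $M\to Y_j/O(n)$ have $g(t)$-diameter at most $Ct^{1/2}\delta_j$. The claim follows.\\
{\bf 2.} By (\ref{chain}), each $F(\hg(s_i))$ with $i$ large is uniformly biLipschitz to some $F(h_j)$. So the structures given by Proposition \ref{cfg} at the times $s_i$ have rank $k$, and Proposition \ref{contract}.1 applies to them. By Lemma \ref{basic}.1, their bases subconverge in the $C^{1,\alpha}$-topology to $Y_\infty$, along with the $O(n)$-actions. The angle bound gives a uniform positive lower bound for the lengths of the vector fields on these bases that are generated by unit vectors in $o(n)$. Hence $O(n)$ acts on $Y_\infty$ with finite isotropy groups. The limit of $(M,\hg(s_i))$ is $Y_\infty/O(n)$, a Riemannian orbifold of dimension $n-k$. $\square$

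\medskip
\noindent{\bf Example :} There are three nonabelian nilpotent Lie algebras of dimension at most four. In each case the optimal filtration is invariant under the diagonal automorphisms, so it can be computed in the standard basis. The weights are $(\frac43,\frac23,\frac23)$ for the Heisenberg algebra, $(\frac43,1,\frac23,\frac23)$ for its sum with $\R$, and $(\frac43,1,\frac23,\frac13)$ for the filiform algebra. Hence a four-dimensional Ricci flow satisfying (\ref{hyp}) has volume $t^{\gamma+o(1)}$ with
\[
\gamma\in\left\{0,\tfrac16,\tfrac13,\tfrac12,\tfrac23,1,\tfrac32,2\right\}.
\]
A locally homogeneous flow on a three-dimensional Heisenberg manifold has diameter comparable to $t^{1/6}$ \cite[Section 3]{Lott07}. So the exponent $\frac12(1-b_k)$ in Theorem \ref{th3}.1 cannot be lowered in general.

\end{document}
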